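\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
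\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\oG}{\overline{G}}
\newcommand{\oK}{\overline{K}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\supp}{supp}

\title{Rational points and quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for moduli spaces of representations of acyclic quivers, over every number field and in every Picard rank. Specifically, let $X$ be a fine projective quiver moduli space of Picard rank $\rho$, and assume that the unstable representations have codimension at least $2$. We show that outside an explicit thin set, the number of rational points of $X$ of anticanonical height at most $B$ is asymptotic to $cB(\log B)^{\rho-1}$, where $c$ is Peyre's constant. The proof counts lattices in quiver representations. It rests on a decomposition of the dual of the effective cone of $X$ into simplicial cones, indexed by flags of subrepresentations that are unique in a general representation. As an example, we obtain the conjecture for the quotient of $(\mathbb{P}^1)^m$ by $\mathrm{PGL}_2$ for every odd $m \geq 5$.
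\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth Fano variety over a number field. Manin and his collaborators predicted in \cite{FMT, BM} that the number of rational points of $X$ of anticanonical height at most $B$ grows like $B(\log B)^{\rho-1}$, where $\rho$ is the Picard rank of $X$, once accumulating subsets have been discarded. In \cite{Peyre95} Peyre proposed a formula for the leading constant in terms of a Tamagawa measure. Batyrev and Tschinkel \cite{BT96} showed that it is not always enough to discard a proper closed subset, and the conjecture is now stated with a thin exceptional set \cite{Peyre03, LST}.

Several of the basic known cases are moduli spaces of quiver representations. This is so for flag varieties of type $A$, treated by Franke, Manin and Tschinkel \cite{FMT} and by Thunder \cite{Thunder}. It is so for many toric varieties, treated by Batyrev and Tschinkel \cite{BT98} and by Salberger \cite{Salberger}. It is also so for the split quintic del Pezzo surface, treated by de la Bret\`eche \cite{Breteche02} over $\Q$ and by Bernert and Derenthal \cite{BD} over number fields, and for the (singular) Segre cubic \cite{Breteche07}. These proofs use either a group acting with a dense orbit or the explicit equations of a universal torsor. Neither is available for a general quiver moduli space.

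In this paper, we prove the conjecture for all the Fano quiver moduli of Franzen, Reineke and Sabatini \cite{FRS}, and for their analogs with other stability conditions. We work on the smooth Artin stack of all representations, whose integral points are representations on Hermitian lattices. Once the lattices are fixed, there are no equations left to solve. Two difficulties take their place. The stack is not separated, so a rational point of $X$ has many integral lifts, and these must be weighted so that they have total mass $1$. More seriously, the lattices attached to a typical rational point can be very far from semistable. In Picard rank greater than $1$, a positive proportion of the main term may come from the cusps of the space of lattices, and we must determine which cusps contribute.

\subsection{Conventions}\label{subsectionConventions}

We fix a number field $K$, with algebraic closure $\oK$ and ring of adeles $\A$. A subset of the $K$-points of a variety is \emph{thin} if it is contained in a finite union of proper closed subsets and images of $K$-points under dominant, generically finite morphisms of degree at least $2$ from integral varieties.

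We fix a finite quiver $Q$ without oriented cycles, with vertex set $Q_0$ of cardinality $n \geq 2$, and a vector $\bd = (d_i) \in \Z_{>0}^{Q_0}$ with $\gcd(d_i) = 1$. Set
\[
	V = \bigoplus_{i \to j} \Hom(K^{d_i}, K^{d_j}), \qquad G = \prod_{i \in Q_0} \GL_{d_i}, \qquad \oG = G/\bG_m,
\]
where the sum is over the arrows of $Q$ and $\bG_m$ is the group of scalars. We identify a linear form $\chi: \Z^{Q_0} \to \Z$ with the character $\prod_i \det(g_i)^{\chi_i}$ of $G$. If $\theta(\bd) = 0$, a representation in $V(\oK)$ is \emph{$\theta$-semistable} (resp.~\emph{$\theta$-stable}) if $\theta(\beta) \geq 0$ (resp.~$\theta(\beta) > 0$) for the dimension vector $\beta$ of every proper nonzero subrepresentation.

\subsection{The conjecture}

We recall the conjecture in the only case we need. Let $X$ be a smooth projective variety over $K$ such that $\Pic(X) = \Pic(X_{\oK})$ is free of rank $\rho$ and the Brauer group of $X$ is constant. A continuous adelic metric on $-K_X$ defines a height $\Ht: X(K) \to \R_{>0}$ and a Tamagawa measure $\tau_X$ on $X(\A)$; both are recalled in Section \ref{sectionRationalPoints}. Set
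\[
	\alpha(X) = \frac{1}{(\rho-1)!} \int_{\Eff(X)^\vee} e^{-(-K_X, u)} \,\diff u,
\]
where $\diff u$ gives covolume $1$ to the lattice dual to $\Pic(X)$.

\begin{conjecture}[Manin, Peyre]\label{conjectureManin}
If $X$ is Fano and $X(K)$ is not thin, there is a thin set $Z \subset X(K)$ such that
\[
	\#\{x \in X(K) \setminus Z \mid \Ht(x) \leq B\} \sim \alpha(X)\, \tau_X(X(\A))\, B (\log B)^{\rho - 1}.
\]
\end{conjecture}

\subsection{Main results}

We prove Conjecture \ref{conjectureManin}, along with its refinement to equidistribution, for quiver moduli.

\begin{theorem}\label{mainTheorem}
Let $\theta$ be such that every $\theta$-semistable representation in $V$ is $\theta$-stable, and assume that the complement of the stable locus $V^s$ has codimension at least $2$ in $V$. Let $X = V^s/\oG$, which has Picard rank $\rho = n-1$. Then there is a thin set $Z_0 \subset X(K)$ with the following property. For every thin set $Z \supset Z_0$, every continuous adelic metric on $-K_X$, and every continuous function $F: X(\A) \to \R$,
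\[
	\lim_{B \to \infty} \frac{1}{B(\log B)^{\rho-1}} \sum_{\substack{x \in X(K) \setminus Z \\ \Ht(x) \leq B}} F(x) = \alpha(X) \int_{X(\A)} F \,\diff\tau_X.
\]
\end{theorem}

\begin{remark}
The codimension hypothesis is usually called ample stability. The varieties of \cite{FRS} are obtained by taking $\theta$ to be the determinant of $V$. For other $\theta$ the variety $X$ need not be Fano, although $-K_X$ is always big.
\end{remark}

\begin{remark}
The set $Z_0$ is given in Definition \ref{definitionThinSet}. Apart from a proper closed subset, it consists of the representations with a $K$-rational subrepresentation of dimension vector $\beta$, for those $\beta$ such that a general representation has finitely many, and at least two, such subrepresentations over $\oK$. We do not claim that $Z_0$ is the smallest possible exceptional set.
\end{remark}

For odd $m \geq 5$, let $X_m$ be the GIT quotient of $(\bP^1)^m$ by $\PGL_2$ for the symmetric linearization. It is a smooth Fano variety of dimension $m-3$, and it contains the moduli space $M_{0,m}$ of distinct points as an open subset.

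\begin{corollary}\label{corollaryPointsOnLine}
For every odd $m \geq 5$ and every continuous adelic metric on $-K_{X_m}$,
\[
	\#\{x \in M_{0,m}(K) \mid \Ht(x) \leq B\} \sim \frac{\tau_{X_m}(X_m(\A))}{2^{m-2}(m-2)\,(m-2)!}\, B(\log B)^{m-1}.
\]
\end{corollary}

The surface $X_5$ is the quintic del Pezzo surface of \cite{Breteche02, BD}. We know of no earlier result for $m \geq 7$.

The proof of Theorem \ref{mainTheorem} goes as follows. As in Peyre's study of all heights at once \cite{Peyre21}, we fix the degrees $u \in \R^{Q_0}$ of the lattices. We then average the number of representations over the space of lattices, in the tradition of Siegel \cite{Siegel} and Bhargava \cite{Bhargava}. In Section \ref{sectionFiltrations}, we attach to each $u$ in the dual effective cone a preferred filtration of a general representation. The resulting cone decomposition plays the role that the fan plays in \cite{Salberger}. In Section \ref{sectionCusps}, we bound the contribution of each cusp. In Section \ref{sectionMeanValue}, we show that only the cusp given by the preferred filtration matters, and that its contribution is the volume one would naively expect. The theorem follows by integrating over $u$.

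\section{Preliminaries}

This section fixes notation for flags of subrepresentations and collects what we need about quiver moduli and adelic groups. From now on, $\theta$ and $X$ are as in Theorem \ref{mainTheorem}.

\subsection{Flags of subrepresentations}

Let $\langle \beta, \gamma \rangle = \sum_i \beta_i\gamma_i - \sum_{i \to j} \beta_i \gamma_j$ be the Euler form, which computes $\dim\Hom - \dim\Ext^1$. Set
\[
	\delta(\beta) = \langle \beta, \bd - \beta \rangle, \qquad \kappa(\beta) = \langle \beta, \bd \rangle - \langle \bd, \beta \rangle.
\]
The linear form $\kappa$ is the character by which $G$ acts on $\det V$.

A \emph{chain} is a sequence $0 < \beta_1 < \dots < \beta_r < \bd$ in $\Z^{Q_0}$, with $r \geq 0$, for the componentwise partial order. A \emph{type} is a family of real numbers $\mu = (\mu_{i,1} \geq \dots \geq \mu_{i,d_i})_{i \in Q_0}$, and we write $\mu \cdot \mu'$ for the standard inner product. For $0 \leq \beta \leq \bd$, let $\one_\beta$ be the type whose $(i,s)$ entry is $1$ if $s \leq \beta_i$ and is $0$ otherwise. Every type can be written uniquely as
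\begin{equation}\label{equationType}
	\mu = t\one_\bd + t_1 \one_{\beta_1} + \dots + t_r \one_{\beta_r}
\end{equation}
with $t \in \R$, all $t_k > 0$, and $(\beta_k)$ a chain, which we call the chain of $\mu$. Set
\[
	\deg \mu = \Big(\sum_s \mu_{i,s}\Big)_{i} = t\bd + \sum_k t_k \beta_k \in \R^{Q_0}, \qquad \Delta(\mu) = \sum_k t_k \delta(\beta_k).
\]
The coordinates on $V$ are matrix entries. We give the $(s',s)$ entry of an arrow $i \to j$ the \emph{weight} $\mu_{j,s'} - \mu_{i,s}$. An integral type is a cocharacter $z \mapsto z^\mu$ of $G$, and these are its weights on $V$.

\begin{notation}\label{notationChain}
We attach the following objects to a chain.
\begin{itemize}
\item The \emph{standard flag} is the flag whose $k$th step is spanned, at the vertex $i$, by the first $\beta_{k,i}$ basis vectors.
\item $P = LU \subset G$ is its stabilizer, with $L$ block diagonal and $U$ the unipotent radical.
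\item $V^{0}$ and $V^{>0}$ are the coordinate subspaces of $V$ of zero and of positive weight, for any type with this chain. Their sum $V^{\geq 0}$ consists of the representations that preserve the standard flag, and $U$ acts trivially on $V^{\geq 0}/V^{>0}$.
\item $\pi: G \times^P V^{\geq 0} \to V$ is the action map. It is projective, and its fiber over $v$ parametrizes the flags of subrepresentations of $v$ with dimension vectors $\beta_1, \dots, \beta_r$.
\end{itemize}
For the chain with the single member $\beta$ we write $\pi_\beta$. Its source has dimension $\dim V + \delta(\beta)$.
\end{notation}

\begin{definition}
A chain is \emph{generic} if $\pi$ is surjective. A vector $\beta$ with $0 < \beta < \bd$ is \emph{generic} if $\pi_\beta$ is surjective, and is \emph{distinguished} if $\pi_\beta$ is birational. A chain is \emph{distinguished} if it is generic and all of its members are distinguished.
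\end{definition}

Subchains of generic chains are generic. We have $\delta(\beta) \geq 0$ if $\beta$ is generic and $\delta(\beta) = 0$ if $\beta$ is distinguished. For a distinguished chain, $\pi$ is surjective and generically injective, so it is birational.

Let $w^+(\mu)$ be the sum of the positive weights of the coordinates of $V$, and let $\sigma(\mu) = \sum_i \sum_{s < s'} (\mu_{i,s} - \mu_{i,s'})$. Then
\begin{equation}\label{equationWeights}
	w^+(\mu) - \sigma(\mu) = \kappa(\deg\mu) - \Delta(\mu).
\end{equation}
Indeed, for a fixed chain both sides are linear in $(t, t_1, \dots, t_r)$, and for $\mu = \one_\beta$ both are equal to $-\langle \bd - \beta, \beta \rangle$. The sum of all the weights is $\kappa(\deg\mu)$.

\subsection{Quiver moduli}

By \cite{King}, the variety $X$ is smooth and projective and $V^s \to X$ is a $\oG$-torsor. Since $\gcd(d_i) = 1$, we have $G \cong \oG \times \bG_m$, so this torsor is Zariski locally trivial. Thus $X(K) = V^s(K)/\oG(K)$ and $X(\A) = V^s(\A)/\oG(\A)$. It also follows that $X$ is stably rational, so its Brauer group is constant.

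Let $\cC \subset \R^{Q_0}$ be the cone generated by $\pm\bd$ and the generic vectors. The next proposition is essentially due to King \cite{King} and Schofield \cite{Schofield}.

\begin{proposition}\label{propositionGeometry}
We have $\Pic(X) = \Pic(X_{\oK}) = \{\chi \mid \chi(\bd) = 0\}$, and $-K_X$ corresponds to $\kappa$. The cone $\Eff(X)^\vee$ is the image of $\cC$ in $\R^{Q_0}/\R\bd$, and $\kappa$ is positive on $\Eff(X)^\vee \setminus \{0\}$.
\end{proposition}

\begin{proof}
Line bundles on $X$ are $\oG$-equivariant line bundles on $V^s$. By the codimension hypothesis these are given by characters $\chi$ of $\oG$, and their sections are the semi-invariants of weight $\chi$ on $V$. The tangent bundle of $X$ pulls back to $V/\mathrm{Lie}(\oG)$, whose determinant is $\kappa$. By \cite[Proposition 3.1]{King}, a positive multiple of $\chi$ has a nonzero section if and only if a general representation is $\chi$-semistable, that is, if and only if $\chi \geq 0$ on $\cC$.

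Finally, let $\beta$ be generic, and let $N$ be a subrepresentation of dimension vector $\beta$ of a stable representation $M$. The endomorphisms of $M$ are scalars, so $\Hom(M/N, N) = 0$ and $\Ext^1(M/N, N) \neq 0$. Therefore $\kappa(\beta) = \delta(\beta) - \langle \bd - \beta, \beta \rangle > 0$.
\end{proof}

\subsection{Adelic groups}\label{subsectionAdelic}

Choose Haar measures on the completions $K_\fp$, almost all giving mass $1$ to $\cO_\fp$, whose product gives mass $1$ to $\A/K$. Let $\zeta^*$ be the residue at $1$ of the zeta function of $K$. Set $\lambda_\fp = (1 - 1/N\fp)^{-1}$ for finite $\fp$ and $\lambda_\fp = 1$ for infinite $\fp$. If $Y$ is an open subset of an affine space $W$ whose complement has codimension at least $2$, then $Y(\A)$ has full measure in $W(\A)$ because $\sum N\fp^{-2}$ converges. We extend functions on $Y(\A)$ by zero.

Let $H$ be either $\oG$ or the semidirect product of a product of general linear groups with a unipotent group. Let $e$ be the rank of its character group $X^*(H)$, and let $\omega_H$ be a nonzero left invariant top form. We give $H(\A)$ the measure $(\zeta^*)^{-e}\prod_\fp \lambda_\fp^{e} |\omega_H|_\fp$, and we define
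\[
	\deg: H(\A) \to \Hom(X^*(H), \R): h \mapsto (\chi \mapsto -\log|\chi(h)|).
\]
General linear groups and unipotent groups have Tamagawa number $1$ \cite{Weil}, and hence so does $H$. Explicitly,
\begin{equation}\label{equationTamagawa}
	\int_{H(\A)/H(K)} f(\deg h)\, \diff h = \int f(u)\, \diff u,
\end{equation}
where $\diff u$ gives covolume $1$ to the lattice dual to $X^*(H)$. For $u \in \R^{Q_0}$, let $G(\A)_u = \deg^{-1}(u)$. The measure on $G(\A)$ induces measures on these cosets, and each $G(\A)_u/G(K)$ has mass $1$.

For $w \in \R$, let $z_w$ be the idele with component $e^{-w/[K:\Q]}$ at each infinite place and $1$ at each finite place. For a type $\mu$, let $a_\mu \in G(\A)$ be diagonal with entries $z_{\mu_{i,s}}$. Then $\deg a_\mu = \deg\mu$, and $a_\mu$ multiplies a coordinate of weight $w$ by $z_w$. Reduction theory \cite{Borel} provides a compact set $C_0 \subset G(\A)$ such that
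\begin{equation}\label{equationReduction}
	G(\A) = \bigcup_{\mu \text{ an integral type}} C_0\, a_\mu\, G(K).
\end{equation}

\begin{lemma}\label{lemmaScaling}
Let $\mu$ be a type, let $P = LU$ be attached to its chain, and let $\Gamma \subset L(K)$ be a subgroup. If $\Phi \geq 0$ is a measurable function on $G(\A)$ that is right invariant under $U(\A)\Gamma$, then
\[
	\int_{G(\A)_u/U(K)\Gamma} \Phi(g a_\mu^{-1})\, \diff g = e^{-\sigma(\mu)} \int_{G(\A)_{u - \deg\mu}/U(K)\Gamma} \Phi(g)\, \diff g.
\]
\end{lemma}

\begin{proof}
The element $a_\mu$ centralizes $\Gamma$, so the left side is the integral of $\Phi$ over $G(\A)_{u - \deg\mu}/(a_\mu U(K) a_\mu^{-1})\Gamma$. Now integrate first along $U(\A)$, where $\Phi$ is constant. The covolume of $a_\mu U(K) a_\mu^{-1}$ in $U(\A)$ is $e^{-\sigma(\mu)}$ times that of $U(K)$.
\end{proof}

\section{Filtrations of a general representation}\label{sectionFiltrations}

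This section is purely geometric. Its purpose is to show that the distinguished chains decompose $\Eff(X)^\vee$ into simplicial cones, and that each maximal cone gives a new presentation of the stack $[V/G]$ away from codimension $2$.

\begin{theorem}\label{theoremFiltrations}
\begin{enumerate}[(a)]
\item\label{partIndependent} If $(\beta_1, \dots, \beta_r)$ is a distinguished chain, then $\beta_1, \dots, \beta_r, \bd$ are linearly independent.
\item\label{partUnique} Every $u \in \cC$ is the degree of exactly one type whose chain is distinguished.
\item\label{partSlice} Fix a distinguished chain with $r = n-1$. Then $L$ has an open orbit $O \subset V^0$, and there is a point $v_0 \in O(K)$ whose stabilizer $L_0 \subset L$ is a product of general linear groups over $K$. Set
\[
	H = L_0 U, \qquad W = v_0 + V^{>0}.
\]
The action map identifies $G \times^H W$ with an open subset $V^\circ \subset V$ whose complement has codimension at least $2$. Moreover, $V^\circ \cap V^{\geq 0} = O + V^{>0}$, and restriction $X^*(G) \to X^*(H)$ is an isomorphism.
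\end{enumerate}
\end{theorem}

We call a distinguished chain \emph{maximal} if $r = n-1$. Parts (\ref{partIndependent}) and (\ref{partUnique}) give the formula
\begin{equation}\label{equationAlpha}
	\alpha(X) = \frac{1}{(n-2)!} \sum_{\text{maximal chains}} \frac{|\det(\beta_1, \dots, \beta_{n-1}, \bd)|}{\kappa(\beta_1) \cdots \kappa(\beta_{n-1})}.
\end{equation}

\begin{remark}
Distinguished chains are close relatives of the Schur sequences of Derksen and Weyman \cite{DW} and of the well covering pairs of Ressayre \cite{Ressayre}, which describe the faces of effective cones. The Jacobian in Lemma \ref{lemmaJacobian} is a standard tool in that theory. The minimization in Subsection \ref{subsectionExistence} is modeled on Kempf's \cite{Kempf}.
\end{remark}

We work over $\oK$ in this section unless we say otherwise.

\subsection{Covariants of distinguished subrepresentations}

\begin{lemma}\label{lemmaJacobian}
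Fix a distinguished chain. There is a nonempty $L$-stable open subset $\Omega \subset V^0$ such that $\pi$ maps $G \times^P(\Omega + V^{>0})$ isomorphically onto an open subset $V' \subset V$, and $\pi^{-1}(V') = G \times^P(\Omega + V^{>0})$.
\end{lemma}

\begin{proof}
Since $\pi$ is birational, $\mathrm{Lie}(G)/\mathrm{Lie}(P)$ and $V/V^{\geq 0}$ have the same dimension. For $v \in V^{\geq 0}$, let $J(v)$ be the determinant of the map $\xi \mapsto \xi v$ between them. Then $\pi$ is \'etale at $(1,v)$ if and only if $J(v) \neq 0$, so $J$ is a nonzero polynomial.

Let $\mu$ be an integral type with the given chain. Its weights on $\mathrm{Lie}(G)/\mathrm{Lie}(P)$ add up to $-\sigma(\mu)$, and its weights on $V/V^{\geq 0}$ add up to $\kappa(\deg\mu) - w^+(\mu)$. By \eqref{equationWeights},
\[
	J(z^\mu v) = z^{\Delta(\mu)} J(v) = J(v).
\]
Letting $z \to 0$, we see that $J(v)$ depends only on the component of $v$ in $V^0$. Set $\Omega = V^0 \cap \{J \neq 0\}$, so that $G \times^P(\Omega + V^{>0})$ is the \'etale locus of $\pi$. By Zariski's main theorem, the proper birational map $\pi$ is an isomorphism over a neighborhood of the image of any point of this locus.
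\end{proof}

\begin{lemma}\label{lemmaCovariant}
For each distinguished vector $\beta$, there is a linear form $\chi_\beta$ on $\R^{Q_0}$ such that
\[
	\chi_\beta(\gamma) \leq \one_\beta \cdot \one_\gamma
\]
for every generic vector $\gamma$. Equality holds if $\beta$ and $\gamma$ belong to a common distinguished chain, and it also holds for $\gamma = \bd$.
\end{lemma}

\begin{proof}
Sending a general representation to its unique subrepresentation of dimension vector $\beta$ defines a $G$-equivariant rational map from $V$ to the projective space of lines in $\bigotimes_i \bigwedge^{\beta_i} \oK^{d_i}$. Represent it by a polynomial map $c: V \to \bigotimes_i \bigwedge^{\beta_i} \oK^{d_i}$ whose coordinates have no common factor. Then $c(v) \neq 0$ wherever the rational map is defined. Since $c$ is unique up to a scalar, there is a character $\chi_\beta$ of $G$ with $c(gv) = \chi_\beta(g)^{-1} g\, c(v)$. In particular,
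\begin{equation}\label{equationCovariant}
	c(z^{\one_\gamma} v) = z^{-\chi_\beta(\gamma)}\, z^{\one_\gamma} c(v).
\end{equation}
The largest weight of $\one_\gamma$ on the target of $c$ is $\sum_i \min(\beta_i, \gamma_i) = \one_\beta \cdot \one_\gamma$, and it is attained on the line given by the standard subspaces.

If $\gamma$ is generic, there is a $v$ with $c(v) \neq 0$ that preserves the standard subspaces of dimensions $\gamma_i$. The left side of \eqref{equationCovariant} then has a limit as $z \to 0$, which gives the inequality. Now fix a distinguished chain containing $\beta$, let $\gamma$ be a member of it or be $\bd$, and take $v \in \Omega$. By Lemma \ref{lemmaJacobian}, $c(v)$ spans the standard line. Since $z^{\one_\gamma}$ fixes $v$, the equality follows from \eqref{equationCovariant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremFiltrations}(\ref{partIndependent}) and of uniqueness in (\ref{partUnique})]
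Suppose that $c\bd + \sum c_k\beta_k = 0$, and set $\nu = c\one_\bd + \sum c_k \one_{\beta_k}$. Applying $\chi_{\beta_k}$ to the relation gives $\one_{\beta_k} \cdot \nu = 0$, and adding up its coordinates gives $\one_\bd \cdot \nu = 0$. Thus $\nu \cdot \nu = 0$. The types $\one_\bd, \one_{\beta_1}, \dots, \one_{\beta_r}$ are linearly independent, so all the coefficients vanish.

Next let $\mu$ and $\mu'$ be types of degree $u$ with distinguished chains, and write $\mu$ as in \eqref{equationType}. Lemma \ref{lemmaCovariant} gives
\[
	\one_{\beta_k} \cdot \mu' \geq \chi_{\beta_k}(u) = \one_{\beta_k} \cdot \mu,
\]
and we also have $\one_\bd \cdot \mu' = \one_\bd \cdot \mu$. Therefore $\mu \cdot \mu' \geq \mu \cdot \mu$. By symmetry $\mu \cdot \mu' \geq \mu' \cdot \mu'$, so $(\mu - \mu') \cdot (\mu - \mu') \leq 0$.
\end{proof}

\subsection{Filtrations of minimal norm}\label{subsectionExistence}

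\begin{proof}[Proof of existence in Theorem \ref{theoremFiltrations}(\ref{partUnique})]
Let $M \in V(\oK)$ be general. Then $M$ has a flag of subrepresentations for a given chain exactly when that chain is generic. Also, $M$ has at least two subrepresentations of dimension vector $\beta$ whenever $\beta$ is generic and not distinguished.

A decreasing $\R$-filtration of $M$ by subrepresentations has a type, obtained by listing its weights at each vertex in decreasing order. The types that occur are those with generic chain, and they form a closed set. Two filtrations $\mathcal{F}_1$ and $\mathcal{F}_2$ have a sum, whose step of index $s$ is the subrepresentation $\sum_{s'} \mathcal{F}_1^{s'} \cap \mathcal{F}_2^{s-s'}$. At each vertex there is a basis adapted to both filtrations, and in this basis the weights of the sum are the sums of the weights. In particular degrees add, so every $u \in \cC$ is the degree of some filtration.

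Choose a filtration of degree $u$ whose type $\mu$ has minimal norm. Write $\mu$ as in \eqref{equationType}, and let $N_1 \subset \dots \subset N_r$ be the underlying flag. Fix $k$, set $\varepsilon = t_k/2$, and let
\[
	\mu' = \mu - \varepsilon\one_{\beta_k} = t\one_\bd + \sum_l t'_l \one_{\beta_l}.
\]
Let $N$ be any subrepresentation of dimension vector $\beta_k$. Add the filtration with flag $(N_l)$ and type $\mu'$ to the filtration with flag $(N)$ and type $\varepsilon\one_{\beta_k}$. The result has degree $u$, and the squared norm of its type is
\[
	\mu' \cdot \mu' + \varepsilon^2 \dim N + 2\varepsilon \Big( t \dim N + \sum_l t'_l \dim(N_l \cap N) \Big),
\]
where $\dim$ is the total dimension. For $N = N_k$ this equals $\mu \cdot \mu$. For $N \neq N_k$ it is smaller, because all $t'_l > 0$ and $\dim(N_l \cap N) \leq \dim(N_l \cap N_k)$, with strict inequality when $l = k$. By minimality, $N_k$ is the only subrepresentation of dimension vector $\beta_k$, so $\beta_k$ is distinguished.
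\end{proof}

\subsection{Maximal chains}

\begin{proof}[Proof of Theorem \ref{theoremFiltrations}(\ref{partSlice})]
We first show that every $G$-stable prime divisor in $V$ contains $V^0$. Such a divisor is defined by a semi-invariant $f$, of weight $\chi$ say. The cocharacters $\one_{\beta_1}, \dots, \one_{\beta_{n-1}}, \one_\bd$ fix $V^0$ pointwise. If $f$ were nonzero at a point of $V^0$, then $\chi$ would vanish on $\beta_1, \dots, \beta_{n-1}, \bd$, so $\chi = 0$ by (\ref{partIndependent}). This is impossible, as $Q$ has no oriented cycles and so all invariants are constant.

Let $\Omega$ and $V'$ be as in Lemma \ref{lemmaJacobian}. Since $\Omega \subset V'$, the complement of $V'$ contains no divisor. Also $\Omega$ contains no $L$-stable prime divisor $Y$, since the closure of $G \times^P (Y + V^{>0})$ in $V$ would be a $G$-stable prime divisor disjoint from $\Omega \setminus Y$. Hence every $L$-invariant rational function on $V^0$ is constant, and Rosenlicht's theorem gives an open orbit $O \subset \Omega$. Its complement in $\Omega$ is $L$-stable, so it has codimension at least $2$. Therefore
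\[
	V^\circ = G \times^P (O + V^{>0}) \subset V'
\]
has complement of codimension at least $2$ in $V$. Since $\pi$ is an isomorphism over $V'$, we have $V^\circ \cap V^{\geq 0} = O + V^{>0}$.

For any $v_0 \in O$, we have $V^\circ = G \times^H W$. Comparing equivariant Picard groups, and using that $V$ and $W$ are affine spaces, we get
\[
	X^*(G) = \Pic^G(V) = \Pic^G(V^\circ) = \Pic^H(W) = X^*(H).
\]
The point $v_0$ is an $n$-tuple of nonzero representations $M_k$, the graded pieces of the flag, and $L_0 = \prod_k \Aut(M_k)$. The rank of $X^*(\Aut(M_k))$ is the number of isomorphism classes of indecomposable summands of $M_k$. Since $X^*(H)$ has rank $n$, each $M_k$ is a power $E_k^{m_k}$ of an indecomposable representation. The orbit of $M_k$ is open, so $\Ext^1(E_k, E_k) = 0$, and the endomorphisms of $E_k$ are therefore scalars \cite[Lemma 4.1]{HR}. The orbit of $E_k$ is open in an affine space, so it has a $K$-point. Choosing each $E_k$ over $K$, we obtain $v_0 \in O(K)$ with $L_0 = \prod_k \GL_{m_k}$.
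\end{proof}

\section{Upper bounds in the cusps}\label{sectionCusps}

We begin by defining the exceptional set and the averages that we wish to estimate.

\begin{definition}\label{definitionThinSet}
Let $Z_0 \subset X(K)$ be the image of the set of $v \in V^s(K)$ satisfying at least one of the following conditions.
\begin{enumerate}[(i)]
\item $v$ has a flag of subrepresentations whose chain is not generic.
\item $v$ has a subrepresentation defined over $K$ whose dimension vector $\beta$ is generic, is not distinguished, and satisfies $\delta(\beta) = 0$.
\item $v \notin V^\circ$ for some maximal chain.
\end{enumerate}
\end{definition}

Conditions (i) and (iii) define proper closed subsets. In (ii), $\pi_\beta$ descends to a generically finite map of degree at least $2$ from a geometrically integral variety onto $X$. Thus $Z_0$ is thin.

Until the end of Section \ref{sectionRationalPoints}, fix a thin set $Z \supset Z_0$, and let $\cV \subset V^s(K)$ be the preimage of $X(K) \setminus Z$. In this section and the next, also fix a continuous function $\phi \geq 0$ with compact support on $V^s(\A)$. Implied constants may depend on $\phi$. For $u \in \R^{Q_0}$, set
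\[
	I(\phi, u) = \int_{G(\A)_u/G(K)} \sum_{v \in \cV} \phi(gv) \,\diff g.
\]

\begin{theorem}\label{theoremUpperBound}
We have $I(\phi, u) \ll e^{\kappa(u)}$ for all $u$, and $I(\phi,u) = 0$ unless $u$ is within a bounded distance of $\cC$.
\end{theorem}

Let $\cP(u)$ be the set of pairs $(g,v) \in G(\A)_u \times \cV$ with $gv \in \supp\phi$, modulo the relation $(g,v) \sim (g\gamma^{-1}, \gamma v)$ for $\gamma \in G(K)$. With the natural measure on this set, $I(\phi,u)$ is the integral of $\phi(gv)$ over $\cP(u)$. Call a type \emph{admissible} if it is integral, its chain is generic, and each member $\beta$ of its chain either is distinguished or has $\delta(\beta) \geq 1$.

\begin{lemma}\label{lemmaCover}
There is a compact set $C_1 \subset G(\A)$, independent of $u$, with the following property. Let $\cP_\mu(u) \subset \cP(u)$ be the set of classes having a representative with $g \in C_1 a_\mu$. Then $\cP(u)$ is the union of the $\cP_\mu(u)$ over admissible $\mu$. The set $\cP_\mu(u)$ is empty unless $\deg\mu = u + O(1)$, and its measure is $O(e^{\kappa(u) - \Delta(\mu)})$.
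\end{lemma}

\begin{proof}
We will use an elementary fact about a compact set $D \subset \A$. The number of $x \in K$ with $z_w x \in D$ is $O_D(e^{\max(w,0)})$, and by the product formula $x = 0$ is the only one when $w$ is sufficiently negative.

By \eqref{equationReduction}, each class has a representative $(g,v)$ with $g \in C_0 a_{\mu'}$ for an integral type $\mu'$. Then $a_{\mu'} v$ lies in a fixed compact subset of $V(\A)$. So there is a constant $c$ such that the coordinates of $v$ of $\mu'$-weight less than $-c$ vanish. Write $\mu'$ as in \eqref{equationType}, and let $\mu$ be obtained by deleting the terms with $t_k \leq c$. Then $\mu - \mu'$ is bounded, so $g \in C_1 a_\mu$ for a fixed compact set $C_1$. A coordinate of negative $\mu$-weight has $\mu'$-weight less than $-c$, so $v$ preserves the standard flag of the chain of $\mu$. As $v$ satisfies neither (i) nor (ii) of Definition \ref{definitionThinSet}, the type $\mu$ is admissible.

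If $C_1a_\mu$ meets $G(\A)_u$, then $\deg\mu = u + O(1)$. Apply Lemma \ref{lemmaScaling} with $\Gamma$ trivial and $\Phi$ the indicator function of $C_1U(\A)$. Since $U(\A)/U(K)$ is compact and there are finitely many chains, the image of $C_1a_\mu \cap G(\A)_u$ in $G(\A)_u/G(K)$ has measure $O(e^{-\sigma(\mu)})$. For each $g \in C_1a_\mu$, there are $O(e^{w^+(\mu)})$ points $v \in V(K)$ with $gv \in \supp\phi$. We conclude by \eqref{equationWeights}.
\end{proof}

\begin{lemma}\label{lemmaTail}
For $R \geq 0$, the union of the $\cP_\mu(u)$ over admissible $\mu$ with $\Delta(\mu) \geq R$ has measure $O(e^{\kappa(u) - R/2})$, uniformly in $u$ and $R$.
\end{lemma}

\begin{proof}
Let $j \geq 0$ be an integer. We count the admissible $\mu$ with $\deg\mu = u + O(1)$ and $\Delta(\mu) = j$. There are $O(1)$ choices for the chain and for the degree. In \eqref{equationType}, the coefficients of the members that are not distinguished are integers between $1$ and $j$. The other members form a distinguished chain, so by Theorem \ref{theoremFiltrations}(\ref{partIndependent}) the remaining coefficients are then determined by the degree. The count is therefore bounded by a fixed polynomial in $j$. Now sum the estimate of Lemma \ref{lemmaCover} over $j \geq R$.
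\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremUpperBound}]
The bound is Lemma \ref{lemmaTail} with $R = 0$. The vanishing follows from Lemma \ref{lemmaCover}, because the degree of an admissible type lies in $\cC$.
\end{proof}

\section{An asymptotic mean value formula}\label{sectionMeanValue}

In this section we fix a maximal chain $(\beta_1, \dots, \beta_{n-1})$, and we use Notation \ref{notationChain} and the notation of Theorem \ref{theoremFiltrations}(\ref{partSlice}). For $t_1, \dots, t_{n-1} > 0$, set
\[
	\lambda = \sum_k t_k \one_{\beta_k}, \qquad u = \deg\lambda, \qquad a = a_\lambda.
\]
Since $\Delta(\lambda) = 0$, we have $w^+(\lambda) - \sigma(\lambda) = \kappa(u)$. Our aim is the following analog of Siegel's mean value theorem.

\begin{theorem}\label{theoremMeanValue}
As $\min_k t_k \to \infty$,
\[
	e^{-\kappa(u)} I(\phi, u) \longrightarrow \int_{V(\A)} \phi(v) \,\diff v.
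\]
\end{theorem}

Set $W^s = W \cap V^s$ and $\cW = W(K) \cap \cV$. We have $\cV \subset V^\circ(K)$, and $H$-torsors are Zariski locally trivial, so $\cV = G(K) \times^{H(K)} \cW$. Therefore
\begin{equation}\label{equationUnfolded}
	I(\phi,u) = \int_{G(\A)_u/H(K)} \sum_{w \in \cW} \phi(gw) \,\diff g.
\end{equation}
We will compare the sum with
\[
	\Phi(g) = \int_{W(\A)} \phi(gw) \,\diff w.
\]
This function is right invariant under $U(\A)L_0(K)$, and $\Phi(ga) = e^{w^+(\lambda)}\Phi(g)$.

\subsection{Locating the main contribution}

\begin{lemma}\label{lemmaLocalization}
For each $R$, there is a compact set $C_R \subset G(\A)_0$ such that the following holds when $\min_k t_k$ is sufficiently large. If $(g,w) \in G(\A)_u \times \cW$ represents a class in $\cP_\mu(u)$, with $\mu$ admissible and $\Delta(\mu) \leq R$, then $g \in C_R\, a\, H(K)$.
\end{lemma}

\begin{proof}
Delete from $\mu$ the terms of \eqref{equationType} whose $\beta_k$ is not distinguished. This gives a type $\mu' = \mu + O_R(1)$ with distinguished chain and with $\deg\mu' = u + O_R(1)$. In terms of our fixed maximal chain, $\deg\mu' = t'\bd + \sum t'_k\beta_k$ with $t' = O_R(1)$ and $t'_k = t_k + O_R(1)$. When the $t_k$ are large, all $t'_k$ are positive, and Theorem \ref{theoremFiltrations}(\ref{partUnique}) forces $\mu' = t'\one_\bd + \sum t'_k \one_{\beta_k}$. Hence $\mu = \lambda + O_R(1)$.

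There are thus a compact set $C' \subset G(\A)_0$, depending only on $R$ and $\phi$, and an element $\gamma \in G(K)$ with $g\gamma^{-1} \in C'a$. Set $v = \gamma w$. Then $av$ lies in the compact set $C'^{-1}\supp\phi$. The negative $\lambda$-weights are at most $-\min_k t_k$, so $v \in V^{\geq 0}$ once this minimum is large. The component $v^0$ of $v$ in $V^0$ is fixed by $a$, so it belongs to a finite set independent of $u$.

Since $v \in V^\circ$, we have $v^0 \in O(K)$, and $O(K) = L(K)v_0$ by Hilbert's Theorem 90. So $v^0 = \ell v_0$ with $\ell$ in a fixed finite subset of $L(K)$. Both $w$ and $\ell^{-1}\gamma w$ lie in $W$, so $\ell^{-1}\gamma \in H(K)$. As $a$ commutes with $\ell$, we get $g \in C'\ell\, a\, H(K)$.
\end{proof}

\subsection{Counting points on the slice}

We need two sieve results. Densities in $\Z^m$ are taken over the boxes $|x_j| \leq B_j$, with all the $B_j$ tending to infinity at arbitrary rates.
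\begin{itemize}
\item Let $f_1, f_2 \in \Z[x_1, \dots, x_m]$ be coprime over $\Q$. The set of $x$ such that some prime $p > M$ divides both $f_1(x)$ and $f_2(x)$ has upper density tending to $0$ as $M \to \infty$. This is Ekedahl's sieve \cite{Ekedahl} in the form of \cite[Lemma 5.1]{Poonen}, applied in each orthant.
\item The integral points of a thin subset of $K^m$ have closure of measure $0$ in $\prod_\fp \cO_\fp^m$, the product being over finite places. This follows from the bounds for reductions of thin sets in \cite[\S 13.2]{Serre}.
\end{itemize}

\begin{lemma}\label{lemmaSieve}
As $\min_k t_k \to \infty$, we have
\[
	e^{-w^+(\lambda)} \sum_{w \in \cW} \phi(caw) \longrightarrow \Phi(c),
\]
uniformly for $c$ in any compact subset of $G(\A)$.
\end{lemma}

\begin{proof}
The functions $w \mapsto \phi(cw)$ on $W^s(\A)$ are supported in a common compact set and form a compact family for the supremum norm. So it suffices to prove that
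\[
	e^{-w^+(\lambda)} \sum_{w \in \cW} \psi(aw) \longrightarrow \int_{W(\A)} \psi(w) \,\diff w
\]
for each continuous $\psi$ with compact support on $W^s(\A)$.

The map $G \times W \to V$ is smooth, so $W \setminus W^s$ has codimension at least $2$ in $W$. Identify $W$ with $V^{>0}$, and use a basis of $K$ over $\Q$ to identify $W(K)$ with $\Q^m$. The Weil restriction $Y$ of $W^s$ is then an open subset of affine $m$-space over $\Q$ whose complement has codimension at least $2$. The element $a$ divides the $j$th real coordinate by a number $B_j$, where every $B_j \to \infty$ and $\prod_j B_j = e^{w^+(\lambda)}$.

By approximating from above and below, we may replace $\psi$ with the indicator function of a set
\[
	D_\infty \times \prod_{p \in S} D_p \times \prod_{p \notin S} Y(\Z_p),
\]
where $S$ is a sufficiently large finite set of primes, $D_\infty \subset Y(\R)$ is a box, and each $D_p \subset Y(\Q_p)$ is compact and open. After rescaling the coordinates, we may assume $D_p \subset \Z_p^m$. We are now counting points of $\Z^m$ in an expanding box. If we impose only the conditions at the primes $p \leq M$, the Chinese remainder theorem gives the corresponding product of local volumes. By Ekedahl's sieve, the other primes change the density by an amount that tends to $0$ as $M \to \infty$. This proves the limit with $W^s(K)$ in place of $\cW$.

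Finally, $W^s \to X$ is dominant and its nonempty fibers are orbits of the connected group $H$. The preimage $W^s(K) \setminus \cW$ of $Z$ is therefore thin. Its integral points lie in unions of congruence classes of arbitrarily small density, so removing them does not affect the limit.
\end{proof}

\subsection{The volume of the main term}

\begin{lemma}\label{lemmaVolume}
We have
\[
	\int_{G(\A)_0/H(K)} \Phi(g) \,\diff g = \int_{V(\A)} \phi(v) \,\diff v.
\]
\end{lemma}

\begin{proof}
The action map $q: G \times W \to V^\circ$ is a Zariski locally trivial $H$-torsor. We parametrize the fiber through $(g,w)$ by $h \mapsto (gh, h^{-1}w)$. Changing the base point changes this parametrization by a left translation, so $q^*\diff v \wedge \omega_H$ is a well defined, nowhere vanishing top form on $G \times W$. Its ratio with $\det(g|V)\,\omega_G \wedge \diff w$ is a $G$-invariant unit. It is therefore a unit on the affine space $W$, that is, an element of $K^\times$.

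Since $X^*(G) = X^*(H)$, the measures on $G(\A)$ and $H(\A)$ are defined with the same convergence factors, and their degree maps are compatible. Let $f \geq 0$ be a continuous function on $\R^{Q_0}$ with compact support and integral $1$. Integrating along the fibers of $(G(\A) \times W(\A))/H(K) \to V^\circ(\A)$, and using the product formula and \eqref{equationTamagawa} for $H$, we get
\[
	\int_{G(\A)/H(K)} f(\deg g)\, e^{-\kappa(\deg g)}\, \Phi(g) \,\diff g = \int_{V^\circ(\A)} \phi(v) \,\diff v.
\]
The complement of $V^\circ$ has codimension at least $2$, so the right side is the integral over $V(\A)$. Now take $f$ to be supported in the open cone $\R\bd + \sum_k \R_{>0}\beta_k$. For $u'$ in this cone, Lemma \ref{lemmaScaling} with $\Gamma = L_0(K)$ and \eqref{equationWeights} give
\[
	\int_{G(\A)_{u'}/H(K)} \Phi(g) \,\diff g = e^{\kappa(u')} \int_{G(\A)_0/H(K)} \Phi(g) \,\diff g,
\]
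and the lemma follows.
\end{proof}

These three lemmas combine to give the main result of the section.

\begin{proof}[Proof of Theorem \ref{theoremMeanValue}]
Fix $R$, let $C \subset G(\A)_0$ be a compact set containing $C_R$, and set $E = C\,U(\A)L_0(K)$. Then $E/H(K)$ has finite measure, and $Ea$ is right invariant under $H(K)$. Let $I_E(u)$ be the part of the integral \eqref{equationUnfolded} over $Ea/H(K)$. By Lemmas \ref{lemmaCover}, \ref{lemmaTail} and \ref{lemmaLocalization},
\[
	0 \leq I(\phi,u) - I_E(u) \ll e^{\kappa(u) - R/2}
\]
when $\min_k t_k$ is large, with an implied constant independent of $R$ and $C$.

Write $U(\A) = C_U U(K)$ with $C_U$ compact. The sets $aC_Ua^{-1}$ stay in a fixed compact set, so $Ea \subset C'' a H(K)$ for a compact set $C''$ independent of $u$. Lemma \ref{lemmaSieve} therefore shows that, uniformly for $g \in Ea$,
\[
	\sum_{w \in \cW} \phi(gw) = e^{w^+(\lambda)} \big( \Phi(ga^{-1}) + o(1) \big).
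\]
Integrating by means of Lemma \ref{lemmaScaling}, and using $w^+(\lambda) - \sigma(\lambda) = \kappa(u)$, we find
\[
	e^{-\kappa(u)} I_E(u) \longrightarrow \int_{E/H(K)} \Phi(g) \,\diff g.
\]
Now let $C$ exhaust $G(\A)_0$, apply Lemma \ref{lemmaVolume}, and let $R \to \infty$.
\end{proof}

\section{Rational points of bounded height: proof of Theorem \ref{mainTheorem}}\label{sectionRationalPoints}

It remains to integrate over the degree and to account for the lifts of a rational point. Scalars act trivially on $V$, so $I(\phi,u)$ depends only on the class of $u$ in $\R^{Q_0}/\R\bd = \Pic(X)^\vee_\R$. It equals the corresponding average over the fiber of $\deg: \oG(\A)/\oG(K) \to \Pic(X)_\R^\vee$. In this section, $u$ ranges over $\Pic(X)^\vee_\R$.

\begin{proposition}\label{propositionIntegrateDegree}
Let $\phi \geq 0$ be continuous with compact support on $V^s(\A)$. As $T \to \infty$,
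\[
	\frac{1}{e^T T^{\rho-1}} \int_{\kappa(u) \leq T} I(\phi,u) \,\diff u \longrightarrow \alpha(X) \int_{V(\A)} \phi(v) \,\diff v.
\]
\end{proposition}

\begin{proof}
Let $\cB$ be the union of the closed cones spanned by the distinguished chains that are not maximal. By Theorem \ref{theoremFiltrations}, $\Eff(X)^\vee \setminus \cB$ is the disjoint union of the open cones spanned by the maximal chains. In particular, $\cB$ contains the boundary of each of these cones and the boundary of $\Eff(X)^\vee$.

The cones in $\cB$ have dimension less than $\rho$, and $\kappa$ is positive on them away from $0$ by Proposition \ref{propositionGeometry}. So for fixed $c$, the integral of $e^{\kappa(u)}$ over the points with $\kappa(u) \leq T$ that are within distance $c$ of $\cB$ is $o(e^TT^{\rho-1})$. By Theorem \ref{theoremUpperBound}, the same is true for $I(\phi,u)$.

Suppose $c$ is large and $u$ is at distance more than $c$ from $\cB$. If $u \notin \Eff(X)^\vee$, then $I(\phi,u) = 0$ by Theorem \ref{theoremUpperBound}. Otherwise $e^{-\kappa(u)}I(\phi,u)$ is uniformly close to $\int\phi$ by Theorem \ref{theoremMeanValue}. Finally, the set $\{u \in \Eff(X)^\vee \mid \kappa(u) \leq s\}$ has volume $\alpha(X)s^\rho/\rho$, so
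\[
	\int_{u \in \Eff(X)^\vee,\ \kappa(u) \leq T} e^{\kappa(u)} \,\diff u = \alpha(X)\int_0^T e^s s^{\rho-1} \,\diff s \sim \alpha(X)\, e^T T^{\rho-1}. \qedhere
\]
\end{proof}

Next we express the height and the Tamagawa measure on $V^s$. Let $v \in V^s$ have image $x$. The standard generator of $\det V$ and a fixed generator of $\det \mathrm{Lie}(\oG)$ determine a generator $\xi_v$ of $\det T_xX$, and $\xi_{gv} = \det(g|V)^{-1}\xi_v$. Given an adelic metric on $-K_X$, define a continuous function on $V^s(\A)$ by $\Vert v \Vert = \prod_\fp \Vert \xi_{v_\fp} \Vert_\fp^{-1}$. Then
\begin{equation}\label{equationHeight}
	\Vert gv \Vert = e^{-\kappa(\deg g)} \Vert v \Vert, \qquad \text{and} \qquad \Ht(x) = \Vert v \Vert \ \text{ for } v \in V^s(K).
\end{equation}
Peyre's measure is $\tau_X = (\zeta^*)^\rho \prod_\fp \lambda_\fp^{-\rho}\omega_\fp$, where $\omega_\fp = \Vert \xi \Vert_\fp\, |\xi^{-1}|_\fp$ for any local generator $\xi$ of $\det TX$. Its convergence factors are inverse to those of $\oG$. Writing $v_x$ for any lift of $x$, Fubini's theorem thus gives
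\begin{equation}\label{equationFubini}
	\int_{V(\A)} \phi(v) \frac{\diff v}{\Vert v \Vert} = \int_{X(\A)} \int_{\oG(\A)} \phi(gv_x) \,\diff g \,\diff\tau_X(x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
For $\phi$ as in Proposition \ref{propositionIntegrateDegree}, set
\[
	N(\phi, B) = \sum_{\substack{x \in X(K) \setminus Z \\ \Ht(x) \leq B}} \int_{\oG(\A)} \phi(gv_x) \,\diff g = \int_{\oG(\A)/\oG(K)} \sum_{\substack{v \in \cV \\ \Vert v \Vert \leq B}} \phi(gv) \,\diff g.
\]
If $b \leq \Vert v \Vert \leq b'$ on the support of $\phi$, then \eqref{equationHeight} and \eqref{equationTamagawa} for $\oG$ show that
\[
	\int_{\kappa(u) \leq \log(B/b')} I(\phi,u) \,\diff u \leq N(\phi,B) \leq \int_{\kappa(u) \leq \log(B/b)} I(\phi,u) \,\diff u.
\]
A partition of unity writes any $\phi$ as a finite sum of functions for which $b'/b$ is as close to $1$ as we like. Proposition \ref{propositionIntegrateDegree} therefore gives
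\[
	\lim_{B \to \infty} \frac{N(\phi,B)}{B(\log B)^{\rho-1}} = \alpha(X) \int_{V(\A)} \phi(v) \frac{\diff v}{\Vert v \Vert}.
\]

The group $\oG(\A)$ acts properly on $V^s(\A)$ with compact quotient $X(\A)$. So there is a continuous, compactly supported $\phi_0 \geq 0$ whose integral over every orbit is positive. Dividing by this integral, we may assume $\int_{\oG(\A)}\phi_0(gv)\,\diff g = 1$ for all $v$. We may also assume $F \geq 0$. Let $\phi$ be the product of $\phi_0$ and the pullback of $F$. Then $N(\phi,B)$ is the sum in Theorem \ref{mainTheorem}, and by \eqref{equationFubini} the limit above is $\alpha(X)\int F \,\diff\tau_X$.
\end{proof}

\section{Points on the projective line}

We end by making the construction explicit for the varieties $X_m$. Let $m \geq 5$ be odd, let $Q$ have vertices $0, 1, \dots, m$ and one arrow $i \to 0$ for each $i \geq 1$, and let $d_0 = 2$ and $d_1 = \dots = d_m = 1$. A representation is an $m$-tuple $(v_1, \dots, v_m)$ of vectors in the plane. We write a dimension vector as $(b, I)$, where $b = \beta_0$ and $I = \{i \geq 1 \mid \beta_i = 1\}$. Then
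\[
	\kappa(b,I) = mb - 2\,\#I.
\]

\begin{proof}[Proof of Corollary \ref{corollaryPointsOnLine}]
Take $\theta = \kappa$. A representation is semistable exactly when no $v_i$ is zero and no line contains more than $m/2$ of them. As $m$ is odd, such a representation is stable, and as $m \geq 5$, the unstable locus has codimension $2$. So Theorem \ref{mainTheorem} applies, with $X = X_m$ and $\rho = m$.

Suppose the $v_i$ are pairwise independent. Then the proper nonzero subrepresentations consist of a $\bP^1$ of them with dimension vector $(1,\emptyset)$, and exactly one for each of the vectors $(1,\{i\})$ and $(2,I)$ with $\#I < m$. The chains that occur do not depend on $v$. Thus conditions (i) and (ii) of Definition \ref{definitionThinSet} fail on $M_{0,m}$. Each ordering $i_1, \dots, i_m$ of $\{1, \dots, m\}$ gives two maximal chains
\[
	\beta_1 < (2, \{i_1\}) < (2, \{i_1,i_2\}) < \dots < (2, \{i_1, \dots, i_{m-1}\}), \qquad \beta_1 = (2,\emptyset) \ \text{ or } \ \beta_1 = (1,\{i_1\}),
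\]
and there are no others. For the first we have $V^\circ = V$, and for the second $V^\circ = \{v_{i_1} \neq 0\}$. Hence condition (iii) never holds, and we may take $Z = X_m(K) \setminus M_{0,m}(K)$.

The determinants in \eqref{equationAlpha} are $2$ and $1$ for these two chains, so
\[
	\alpha(X_m) = \frac{m!}{(m-1)!} \cdot \frac{1}{2^{m-1}(m-1)!} \left( \frac{2}{2m} + \frac{1}{m-2} \right) = \frac{1}{2^{m-2}(m-2)\,(m-2)!}. \qedhere
\]
\end{proof}

\begin{remark}
For $m = 5$ we recover the known value $\alpha(X_5) = 1/144$. The chains beginning with $(1,\{i_1\})$ correspond to the cusp of the space of rank $2$ lattices, and they account for the proportion $m/(2m-2)$ of $\alpha(X_m)$. So already in this example, more than half of the main term comes from the cusp.
\end{remark}

\end{document}
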